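# A short proof of the Kollár–Voisin theorem on smoothing algebraic cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kollár and Voisin proved that every cycle class on a smooth projective variety $X$ in characteristic $0$ is a flat pushforward of a product of divisors. They deduced that $\mathrm{CH}_d(X)$ is generated by smooth subvarieties when $2d<\dim X$. We prove both theorems from one observation: blowing up the graph of a morphism raises the codimension of its critical locus. The proof also gives strong smoothability with integral coefficients for $2d<\dim X$, which they left open.

## 1. Introduction

We work over a field $k$ of characteristic $0$. Varieties have pure dimension but need not be connected. Chow groups have integral coefficients. Throughout, $X$ is a smooth projective variety of dimension $n\ge 1$; the case $n=0$ is trivial.

### Known results

Borel and Haefliger [BH] asked, for homological equivalence, whether every algebraic cycle is equivalent to a combination of smooth subvarieties. Hironaka [H2] proved this in $\mathrm{CH}_d(X)$ when $d\le 3$ and $2d<n$. Kleiman [Kl] proved it for $(n-d-1)!$ times any class when $2d\le n+1$. Kollár and Voisin settled the whole range $2d<n$.

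**Theorem 1** (Kollár–Voisin [KV, Theorems 1.6 and 1.2]). *Let $z\in \mathrm{CH}_d(X)$.*

*(a) There are a smooth projective variety $Y$, a flat morphism $g\colon Y\to X$ and divisor classes $D_1,\dots,D_c$ on $Y$ such that $z=g_*(D_1\cdots D_c)$. In particular, $z$ is a flat pushforward of Chern classes.*

*(b) If $2d<n$, then $z$ is an integral combination of classes of smooth subvarieties of $X$.*

Benoist [B1, Theorem 0.3] showed that the bound in (b) is optimal for infinitely many $d$.

The proof of (a) in [KV] has two parts. The first shows that flat pushforwards of Chern classes are preserved by three kinds of morphism [KV, §3.3]: inclusions of smooth hypersurfaces, inclusions of zero loci of transverse sections of vector bundles, and blow-ups of such loci. The second and harder part is the "cbs resolution theorem" [KV, Theorem 1.9 and §4]. Through a nested induction controlling quadratic singularities, it finds a sequence of such blow-ups that turns a smooth subvariety of small dimension into a component of such a zero locus.

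Benoist's Bourbaki exposition [B2] follows the same two steps, and includes a refinement due to Kollár [Ko]. Huang's recent extension to algebraic cobordism [Hu] also relies on the cbs resolution theorem. I know of no earlier proof that avoids it.

### What is new

We replace both parts by one elementary lemma, Lemma 3 below. It gives the following statement, which contains Theorem 1.

**Theorem 2.** *Let $z\in \mathrm{CH}_d(X)$.*

*(a) For every $r\ge1$ there are a smooth projective variety $Y$ of dimension $d+rn$, a morphism $g\colon Y\to X$ and divisor classes $D_1,\dots,D_{rn}$ on $Y$ such that*
$$z=g_*(D_1\cdots D_{rn})$$
*and $g$ is smooth outside a closed subset of codimension at least $r$ in $Y$. If $r\ge n$, then $g$ is flat.*

*(b) Suppose $2d<n$, and let $W_1,\dots,W_s\subset X$ be smooth locally closed subvarieties. Then $z$ is an integral combination of classes of smooth closed subvarieties of $X$ that are transverse to every $W_j$.*

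Part (b) solves Kleiman's *strong smoothability* problem with integral coefficients in the range $2d<n$. Kollár and Voisin obtained this for abelian varieties. For general $X$ they obtained proper, but not necessarily smooth, intersections with the $W_j$ [KV, end of §1 and Theorem 5.1].

Two ideas are borrowed, and both are proved here in the form we need.

- The blow-up of the graph, with the formula in Lemma 3(i), comes from [KV, Proposition 3.7]. There it is applied to a finite morphism from a variety of dimension $n-1$, where a single blow-up gives a flat map. The new point is that it improves an *arbitrary* morphism, so it can simply be repeated.
- The passage from (a) to (b) is the Whitney-type dimension count of [H2] and [KV, §2]; see also [B2, §1]. It is easier here, because the critical locus can be avoided altogether.

The proof uses no result from these papers. Like [KV], it uses Hironaka's resolution theorem [H1] once: every integral projective $k$-variety admits a birational morphism from a smooth projective variety. The other inputs are basic intersection theory [F], Bertini's theorem, and the following standard criterion [M, Theorem 23.1]: a morphism $Y\to X$ of smooth varieties is flat if all its fibres have dimension at most $\dim Y-\dim X$.

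## 2. Blowing up the graph

Let $f\colon Z\to X$ be a morphism from a smooth projective variety. Its *critical locus* $\Sigma(f)\subset Z$ is the closed subset where $df\colon T_Z\to f^*T_X$ is not surjective. Equivalently, it is the set where $f$ is not smooth. It may be all of $Z$. We write $\operatorname{codim}\Sigma(f)=\dim Z-\dim\Sigma(f)$, with the value $\infty$ if $\Sigma(f)$ is empty.

The graph $\Gamma\subset Z\times X$ of $f$ is smooth of codimension $n$. Let
$$\tau\colon Z^+=\mathrm{Bl}_\Gamma(Z\times X)\longrightarrow Z\times X$$
be its blow-up, with exceptional divisor $E$, and put
$$p=\mathrm{pr}_Z\circ\tau\colon Z^+\to Z,\qquad f^+=\mathrm{pr}_X\circ\tau\colon Z^+\to X .$$
Then $Z^+$ is smooth and projective of dimension $\dim Z+n$. The map $\pi=p|_E\colon E\to Z$ is a projective bundle with fibre $\mathbb P^{n-1}$, and $\mathcal O(-E)|_E=\mathcal O_E(1)$. Since $\tau(E)=\Gamma$, we have
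$$f^+|_E=f\circ\pi. \tag{1}$$

**Lemma 3.**

*(i) For every $\alpha\in \mathrm{CH}^*(Z)$,*
$$f_*\alpha=f^+_*\big(p^*\alpha\cdot E\cdot(-E)^{n-1}\big).$$

*(ii) We have $\Sigma(f^+)\subset\pi^{-1}(\Sigma(f))$. Consequently*
$$\operatorname{codim}\Sigma(f^+)\ \ge\ \operatorname{codim}\Sigma(f)+1 .$$

*Proof.* (i) Since $\pi$ is a $\mathbb P^{n-1}$-bundle, $\pi_*\big(c_1(\mathcal O_E(1))^{n-1}\big)=[Z]$ by [F, Proposition 3.1(a)]. Hence $\tau_*\big(E\cdot(-E)^{n-1}\big)=[\Gamma]$. By the projection formula, the right-hand side in (i) equals $\mathrm{pr}_{X*}(\mathrm{pr}_Z^*\alpha\cdot[\Gamma])=f_*\alpha$.

(ii) Outside $E$, the map $f^+$ is the restriction of the projection $Z\times X\to X$ to an open subset, so it is smooth there.

Now let $y\in E$ with $\pi(y)\notin\Sigma(f)$. Both $d\pi_y$ and $df_{\pi(y)}$ are surjective. By (1), $df^+_y$ is already surjective on the subspace $T_yE\subset T_yZ^+$. Thus $y\notin\Sigma(f^+)$, which proves the inclusion.

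Finally, the codimension of $\pi^{-1}(\Sigma(f))$ in $E$ equals that of $\Sigma(f)$ in $Z$, and $E$ has codimension one in $Z^+$. ∎

**Proof of Theorem 2(a).** Write $z=\sum a_i[V_i]$ with $V_i\subset X$ integral of dimension $d$. Choose resolutions $\widetilde V_i\to V_i$ and put
$$Z_0=\coprod_i\widetilde V_i,\qquad \alpha_0=\sum_i a_i[\widetilde V_i]\in \mathrm{CH}^0(Z_0).$$
The natural map $f_0\colon Z_0\to X$ satisfies $f_{0*}\alpha_0=z$.

Define inductively
$$Z_{j+1}=Z_j^+,\qquad f_{j+1}=f_j^+,\qquad \alpha_{j+1}=p^*\alpha_j\cdot E\cdot(-E)^{n-1},$$
where $p$ and $E$ are those attached to $f_j$. By Lemma 3,
$$f_{j*}\alpha_j=z\qquad\text{and}\qquad\operatorname{codim}\Sigma(f_j)\ge j\qquad\text{for all } j\ge 0.$$
The class $p^*\alpha_0\cdot E$ is a divisor class, so $\alpha_1$ is a product of $n$ divisor classes. By induction, $\alpha_r$ is a product of $rn$ divisor classes. Take $Y=Z_r$ and $g=f_r$.

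Suppose $r\ge n$, and let $F$ be a fibre of $g$. Then $F\setminus\Sigma(g)$ has dimension at most $\dim Y-n$, because $g$ is smooth there. Also
$$\dim\big(F\cap\Sigma(g)\big)\le\dim\Sigma(g)\le\dim Y-n .$$
So $\dim F\le \dim Y-n$, and $g$ is flat. ∎

*Remark.* The affine model shows why this works. Apply the construction $r$ times to $\{0\}\hookrightarrow\mathbb A^n$. After a change of coordinates one gets the sum map
$$(\mathrm{Bl}_0\mathbb A^n)^r\to\mathbb A^n,\qquad (y_1,\dots,y_r)\mapsto \sigma(y_1)+\dots+\sigma(y_r),$$
where $\sigma$ is the blow-down. This map is a submersion as soon as one $y_i$ lies off the exceptional divisor. So its critical locus has codimension at least $r$. In this form, Lemma 3(ii) resembles the improvement of morphisms under convolution studied by Glazer and Hendel [GH].

## 3. General complete intersections

**Lemma 4.** *Let $g\colon Y\to X$ be a morphism from a smooth projective variety of dimension $d+c$. Assume $2d<n$ and $\operatorname{codim}\Sigma(g)>d$. Let $L_1,\dots,L_c$ be very ample divisor classes on $Y$, and let $W_1,\dots,W_s\subset X$ be smooth locally closed subvarieties.*

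*Then there are $H_i\in|L_i|$ such that $V=H_1\cap\dots\cap H_c$ is smooth of dimension $d$, the map $g|_V$ is a closed embedding, and $g(V)$ is transverse to every $W_j$.*

*Proof.* Let $B=|L_1|\times\dots\times|L_c|$. We show that over $\bar k$ the conclusions hold for all $(H_1,\dots,H_c)$ in a dense open subset of $B_{\bar k}$. This suffices: $B(k)$ is Zariski dense in $B_{\bar k}$ because $k$ is infinite, and the conclusions can be checked over $\bar k$. So assume $k=\bar k$. Put $U=Y\setminus\Sigma(g)$.

*Smoothness.* By Bertini's theorem, a general $V$ is smooth of dimension $d$. Since $\dim\Sigma(g)<c$, it is contained in $U$.

*Embedding.* Call a subscheme $\xi\subset U$ of length two *bad* if it lies in a scheme-theoretic fibre of $g$. A bad subscheme is either a pair of distinct points with the same image, or a point together with a tangent line killed by $dg$. The bad subschemes are therefore parametrized by
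$$(U\times_XU)\setminus\Delta_U\qquad\text{and}\qquad \mathbb P(\ker dg|_U),$$
where $\mathbb P$ denotes the bundle of lines. As $g|_U$ is smooth of relative dimension $d+c-n$, both spaces have dimension at most
$$2(d+c)-n<2c .$$

Since $L_i$ is very ample, containing a given $\xi$ imposes two independent linear conditions on $H_i$. So the condition $\xi\subset V$ has codimension $2c$ in $B$. The pairs $\big(\xi,(H_i)\big)$ with $\xi$ bad and $\xi\subset V$ thus form a family of dimension less than $\dim B$, and a general $V$ contains no bad subscheme. Then $g|_V$ is injective on points and on tangent spaces. Since $V$ is projective, $g|_V$ is a closed embedding.

*Transversality.* Let $W$ be one of the $W_j$. Since $g|_U$ is smooth, $S=U\cap g^{-1}(W)$ is smooth. By Bertini's theorem on $S$, a general $V$ is transverse to $S$. That is, $T_yV+T_yS=T_yY$ for all $y\in V\cap S=V\cap g^{-1}(W)$. The surjection $dg_y$ maps $T_yS$ into $T_{g(y)}W$, so
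$$dg_y(T_yV)+T_{g(y)}W=T_{g(y)}X .$$
Hence $g(V)$ is transverse to $W$. ∎

**Proof of Theorem 2(b).** Apply part (a) with $r=d+1$ to write $z=g_*(D_1\cdots D_c)$ with $\operatorname{codim}\Sigma(g)>d$. Write each $D_i$ as a difference of two very ample classes and expand the product. Then $z$ is a signed sum of classes $g_*(L_1\cdots L_c)$ with all $L_i$ very ample.

By Lemma 4, each such class equals $g_*[V]=[g(V)]$, where $g(V)\cong V$ is smooth and transverse to every $W_j$. The connected components of these $g(V)$ are the required subvarieties. ∎

This completes the proof of Theorem 2, and hence of Theorem 1.

## 4. Complements

Nothing in this section is used above.

### Kollár's refinement

Kollár observed that Theorem 1(a) holds at the level of subvarieties ([Ko, Theorem 2], as stated in [B2, Theorem 0.7]). The same tower of blow-ups proves this too.

**Proposition 5** (Kollár). *Let $A\subset X$ be an integral closed subvariety. There are a flat morphism $g\colon Y\to X$ from a smooth projective variety and a smooth complete intersection of hypersurfaces $V\subset Y$ such that $g$ maps $V$ birationally onto $A$.*

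*Proof.* In the notation of §2, let $V\subset Z$ be a smooth connected complete intersection of dimension $d$. We construct a smooth connected complete intersection $V^+\subset Z^+$ that $p$ maps birationally onto $V$.

For a sufficiently high multiple $M$ of an ample class on $Z\times X$, the class $\tau^*M-E$ is very ample. Take general members $H_1,\dots,H_{n-1}$ of its linear system and put
$$V^+=p^{-1}(V)\cap E\cap H_1\cap\dots\cap H_{n-1}.$$
Here $p^{-1}(V)\cap E=\pi^{-1}(V)$ is a $\mathbb P^{n-1}$-bundle over $V$. By Bertini's theorem, $V^+$ is a smooth complete intersection of dimension $d$. Every fibre of $V^+\to V$ is cut out in $\mathbb P^{n-1}$ by $n-1$ linear equations, so it is a nonempty linear space. Hence $V^+$ is connected. The generic fibre is a linear space of dimension $0$, so $V^+\to V$ is birational. By (1), this map commutes with the maps to $X$.

Now start with $V=Z$ a resolution of $A$, viewed as the intersection of no hypersurfaces, and apply this step $n$ times. The resulting map to $X$ is flat, as shown in §2. ∎

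### Other fields

Characteristic $0$ was used only to resolve the $V_i$ and to know that $k$ is infinite. The proofs of Lemmas 3 and 4 do not use generic smoothness, and they apply Bertini's theorem only to very ample systems. So over any infinite field, Theorem 2 holds for every integral combination of classes $f_*[Z]$, where $Z$ is smooth projective of dimension $d$ and $f\colon Z\to X$ is any morphism.

### Smooth pushforwards

Kollár and Voisin ask whether "flat" can be replaced by "smooth" in Theorem 1(a) [KV, Question 1.11]. We do not settle this. Theorem 2(a) shows that $g$ can be made smooth outside a subset of arbitrarily large codimension, and that is enough for strong smoothability.

## References

[B1] O. Benoist, *On the subvarieties with nonsingular real loci of a real algebraic variety*, Geom. Topol. 28 (2024).

[B2] O. Benoist, *Smoothing low-dimensional algebraic cycles [after Kollár and Voisin]*, Séminaire Bourbaki, Exp. 1228 (November 2024); arXiv:2407.04000. Numbering follows the arXiv version.

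[BH] A. Borel and A. Haefliger, *La classe d'homologie fondamentale d'un espace analytique*, Bull. Soc. Math. France 89 (1961), 461–513.

[F] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[GH] I. Glazer and Y. Hendel, *On singularity properties of convolutions of algebraic morphisms*, Selecta Math. 25 (2019).

[H1] H. Hironaka, *Resolution of singularities of an algebraic variety over a field of characteristic zero I, II*, Ann. of Math. 79 (1964), 109–326.

[H2] H. Hironaka, *Smoothing of algebraic cycles of small dimensions*, Amer. J. Math. 90 (1968), 1–54.

[Hu] C. Huang, *Smoothing low-dimensional cycles in algebraic cobordism*, arXiv:2605.04347 (2026).

[Kl] S. Kleiman, *Geometry on Grassmannians and applications to splitting bundles and smoothing cycles*, Publ. Math. IHÉS 36 (1969), 281–297.

[Ko] J. Kollár, *Smoothing algebraic cycles below the middle dimension*, preprint; cited through [B2].

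[KV] J. Kollár and C. Voisin, *Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension*, Ann. of Math. 200 (2024); arXiv:2311.04714.

[M] H. Matsumura, *Commutative Ring Theory*, Cambridge University Press, 1986.
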